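# Finite-time instanton bubbling for the Yang–Mills flow in dimension five

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth finite-energy solutions of the $SU(2)$ Yang–Mills flow, on $\mathbb R^5$ and on closed five-manifolds, that develop a Type II singularity at a single point. A charge-one instanton concentrates along a circle of radius asymptotic to $\sqrt{2(T-t)}$. For each integer $\ell\ge3$ we obtain the rate $\|\mathbf F(t)\|_\infty=(T-t)^{-(\ell^2-1)/4+o(1)}$, for an open set of circle-invariant initial data. Consequently, Type II singularities and finite-time instanton bubbling occur in every dimension $n\ge5$.

## 1. Introduction

The Yang–Mills flow is $\partial_t\mathbf A=-D_{\mathbf A}^*\mathbf F$, where $\mathbf F$ is the curvature of a connection $\mathbf A$ over an $n$-manifold. A singularity at time $T<\infty$ is of *Type I* if $(T-t)\|\mathbf F(t)\|_\infty$ is bounded, and of *Type II* otherwise.

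### Previous results

- For $n\le4$ there are no finite-time singularities (Råde [Ra], Waldron [W2]). For $n=4$, instantons can bubble off in infinite time [SWZ].
- For $n\ge5$, finite-time blow-up occurs (Naito [Na], Grotowski [Gr]). For $5\le n\le9$, Gastel [Ga] and Weinkove [We] found shrinking solitons, whose stability is studied in [DS, GS, GW]. These solitons are of Type I.
- Type II singularities were constructed for $n\ge11$ by Yi [Yi] and by Bensouilah, Duong and Ghoul [BDG]. They are $SO(n)$-equivariant, and their profile is a radial steady state of infinite energy.
- Kelleher and Streets [KS] showed that every finite-time singularity has a blow-up limit that is either a soliton or a Yang–Mills connection on $S^4$; see also [W3].

To my knowledge, two questions have remained open. Do Type II singularities occur in dimensions $5\le n\le10$? Can an instanton bubble off in finite time in any dimension, as the second alternative of [KS] allows? We answer both affirmatively.

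### The result

Use coordinates $(r,\theta,z)$ on $\mathbb R^5=\mathbb R^2\times\mathbb R^3$, and let the circle act by rotation in $\theta$. Let $M$ be either $\mathbb R^5$, or a closed five-manifold with an isometric circle action that contains a ball equivariantly isometric to a ball about $0\in\mathbb R^5$. An example is $S^5$ with a rotationally symmetric metric that is flat near a pole. On $\mathfrak{su}(2)$ we use the norm $|X|^2=-\operatorname{tr}X^2$.

**Theorem 1.** *Let $\ell\ge3$ be an integer and $\nu=(\ell^2-1)/4$. There are an $SU(2)$-bundle over $M$, a lift to it of the doubly covered circle action, and a nonempty set $\mathcal U$ of smooth invariant finite-energy connections with the following properties. The set $\mathcal U$ is open among such connections in the $H^k$ topology for some $k$. Every Yang–Mills flow starting in $\mathcal U$ has a finite maximal time $T$, and there are circles $\Gamma_t=\{r=a(t),\ z=\zeta(t)\}$ and scales $\lambda(t)>0$ such that, as $t\uparrow T$:*

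**(a)** *The circles collapse to a point $p=(0,z_*)$, with*
$$a(t)=(1+o(1))\sqrt{2(T-t)},\qquad \zeta(t)=z_*+o(\sqrt{T-t}).$$
*The curvature stays locally bounded on $M\setminus\{p\}$.*

**(b)** *$\lambda(t)=(T-t)^{\nu/2+o(1)}$ and $\|\mathbf F(t)\|_\infty=(T-t)^{-\nu+o(1)}$. Since $\nu\ge2$, the singularity is of Type II.*

**(c)** *Rescaled by $\lambda(t)$ about a point of $\Gamma_t$, the flow converges smoothly, modulo gauge and rotations, to the static charge-one instanton pulled back to $\mathbb R^4\times\mathbb R$. Up to scaling and rigid motions, this is the only nonflat smooth blow-up limit on $\mathbb R^5\times(-\infty,0)$.*

**(d)** *Let $\mathbf F^\delta$ be the curvature of $\delta\mathbf A(p+\delta x,T+\delta^2\tau)$. For each $\tau<0$, as $\delta\to0$,*
$$|\mathbf F^\delta(\tau)|^2dx\rightharpoonup 8\pi^2\,\mathcal H^1\big|_{\{r=\sqrt{-2\tau},\,z=0\}},$$
*and $\mathbf F^\delta(\tau)\to0$ locally uniformly off this circle.*

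**Corollary 2.** *For every $n\ge5$ and every compact connected nonabelian Lie group $G$, there are Yang–Mills flows with group $G$ on a closed $n$-manifold that bubble off an instanton in finite time, with each of the Type II rates in (b).*

*Proof.* Pull the solutions back to $M\times\mathbb T^{n-5}$ and extend the structure group by a nontrivial homomorphism $SU(2)\to G$. ∎

The range $n\ge5$ is optimal by [Ra, W2].

Waldron [W3] conjectured that the defect measure vanishes at a finite singular time. Theorem 1 is consistent with this, but (d) shows that the corresponding statement for tangent flows is false. The preprint [CCH, Theorem 1.3] states that a nontrivial smooth soliton always arises as a blow-up limit. Part (c) shows that the instanton alternative cannot be omitted from such a statement.

We do not claim stability under perturbations that break the symmetry.

### The idea

We follow the idea of del Pino, Lai, Musso, Wei and Zhou [DLMWZ] for $u_t=\Delta u+u^3$; see also [DMWZ]. Rotational symmetry turns a supercritical equation into a critical four-dimensional equation with a drift. The drift carries a critical bubble into the axis at the parabolic rate.

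For Yang–Mills the drift alone makes the instanton spread. We therefore let the rotation act on the fibres, with weight $\ell/2$. This produces a Higgs field in the reduced equation, and a Higgs field makes instantons shrink, as observed by 't Hooft [tH]. We prove that, to leading order,
$$\dot a=-\frac1a,\qquad \frac{\dot\lambda}{\lambda}=\frac{1}{4a^2}-\frac{\ell^2}{4a^2}.$$
Thus $\lambda\approx a^\nu$, and $\lambda/a$ decreases exactly when $\ell\ge3$.

The proof is a continuity argument with separate inner and outer estimates. The inner estimates use the self-dual curvature and the stress-energy tensor, as in [W1, W2]. The outer estimate uses a blow-up argument and a Liouville theorem, as in the linear theory of [DLMWZ].

## 2. Preliminaries

### 2.1. Standard facts

**(F1)** Smooth data generate a unique smooth flow, which continues as long as the curvature is bounded ([DK, §6.3], [St], [W1]). On $\mathbb R^5$ we use data that differ by an $H^\infty$ form from a connection that is trivial outside a compact set; the same DeTurck argument applies. By uniqueness, the flow preserves symmetries.

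**(F2)** We have $\partial_t\mathbf F=-\nabla^*\nabla\mathbf F+\mathbf F\#\mathbf F+\mathrm{Rm}\#\mathbf F$. If $|\mathbf F|\le K\le K_0$ on a unit parabolic cylinder, then $|\nabla^k\mathbf F|\le C(k,K_0)K$ on the half cylinder ([We], [W3, §2]). Derivative bounds hold up to the initial time if they hold initially.

**(F3)** On flat $\mathbb R^4$, the self-dual part of $-DD^*F$ is $-\nabla^*\nabla F^++F^+\#F^+$ ([W1, §1]).

**(F4)** A finite-energy anti-self-dual $SU(2)$ connection on $\mathbb R^4$ has energy $\int|F|^2\in8\pi^2\mathbb Z$. If the energy is $8\pi^2$, it is gauge equivalent to a translate and dilate of the connection $A_*$ below ([U], [AHS]).

**(F5)** On a simply connected manifold, suppose that the curvatures of a sequence of connections tend to zero locally uniformly, with all covariant derivatives. Then a subsequence converges in $C^\infty_{\rm loc}$ to the product connection, in suitable gauges on an exhaustion ([DK, §4.4]).

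### 2.2. The instanton

Identify $\mathbb R^4=\mathbb H$ and $\mathfrak{su}(2)=\operatorname{Im}\mathbb H$. Put $g(y)=y/|y|$ and $\langle y\rangle=(1+|y|^2)^{1/2}$. For $\sigma'\in\mathfrak{su}(2)$, let
$$A_*=\frac{g^{-1}dg}{1+|y|^2},\qquad \Phi_{\sigma'}=\frac{|y|^2}{1+|y|^2}\,\sigma' .$$
The gauge transformation $g$ turns these into the smooth fields $\operatorname{Im}(y\,d\bar y)/\langle y\rangle^2$ and $y\sigma'\bar y/\langle y\rangle^2$. Orient $\mathbb R^4$ so that $A_*$ is anti-self-dual. Its curvature $F_*$ satisfies
$$q_*:=|F_*|^2=48\langle y\rangle^{-8},\qquad \int q_*=8\pi^2,\qquad\int|y|^2q_*=16\pi^2. \tag{2.1}$$

The form $A_*$ is divergence free and has no radial component. Also $\sum_i\operatorname{ad}(A_{*i})^2=-8|y|^{-2}\langle y\rangle^{-4}$ and $\Delta(|y|^2\langle y\rangle^{-2})=8\langle y\rangle^{-6}$. Hence $\nabla_i\nabla_i\Phi_{\sigma'}=0$. Integrating $\frac12\Delta|\Phi_{\sigma'}|^2=|D\Phi_{\sigma'}|^2$ gives
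$$\int|D\Phi_{\sigma'}|^2=4\pi^2|\sigma'|^2. \tag{2.2}$$
Moreover $|D\Phi_{\sigma'}|\le C|\sigma'|\langle y\rangle^{-3}$.

Fix $\sigma=\frac\ell2\mathbf i$, so that $|\sigma|^2=\ell^2/2$.

### 2.3. The reduced equations

Scale $M$ so that its flat ball has radius at least $2$. Let $H$ be the slice $\{\theta=0,\ r>0\}$ of this ball, with coordinates $x=(x_1,\dots,x_4)=(r,z)$.

Near the axis, the lifted action will be multiplication by $e^{\theta\sigma}$ in a smooth trivialization. In a frame transported by the action, an invariant connection has the form $A+\Phi\,d\theta$. Here $A$ is a connection on $H$ and $\Phi$ is an adjoint section. In the trivialization near the axis, $\Phi=\sigma+\mathbf A(\partial_\theta)$, so $|\Phi|=|\sigma|$ at $r=0$.

Put $F=F_A$ and $B=D_A\Phi$. Then $|\mathbf F|^2=|F|^2+r^{-2}|B|^2$, and the flow becomes
$$\begin{aligned}\partial_tA_j&=\nabla_iF_{ij}+r^{-1}F_{1j}-r^{-2}[\Phi,B_j],\\ \partial_t\Phi&=\nabla_iB_i-r^{-1}B_1.\end{aligned}\tag{2.3}$$
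Commuting derivatives gives
$$\partial_tB_j=\nabla_i\nabla_iB_j-r^{-1}\nabla_1B_j+2[F_{ji},B_i]+2r^{-1}[F_{1j},\Phi]+r^{-2}\big(\delta_{1j}B_1+[\Phi,[\Phi,B_j]]\big).$$

Let $L_\pm=\partial_t-\Delta\pm r^{-1}\partial_r$, where $\Delta$ is the Laplacian of $\mathbb R^4$. By Kato's inequality, in the sense of distributions,
$$L_+|\Phi|^2=-2|B|^2, \tag{2.4}$$
$$L_+|B|\le C(|F|+r^{-2})|B|+Cr^{-1}|\Phi||F|, \tag{2.5}$$
$$L_-|F^+|\le C|F^+|^2+Cr^{-2}\big((1+|\Phi|^2)|F|+|B|^2+r^{-1}|\Phi||B|\big). \tag{2.6}$$
To get (2.6), apply $D$ to the first equation of (2.3). Then use (F3), the Bianchi identity $\nabla_iF_{1j}-\nabla_jF_{1i}=\nabla_1F_{ij}$, and $DB=[F,\Phi]$.

### 2.4. Centre and scale

Let $q=|F^-|^2-|F^+|^2$ be the charge density. Fix a smooth nonincreasing function $\psi$ with $\psi(s)=1-s^2/2$ on $[0,1]$ and $\psi=0$ on $[2,\infty)$. For $R\ge1$ put $\phi_R(y)=R^2\psi(|y|/R)$. Then $|\nabla^2\phi_R|\le C$, and $\nabla\phi_R=-y$ for $|y|\le R$.

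We define a centre $\xi$ and a scale $\lambda$ by the conditions
$$\int(\nabla\phi_R)\Big(\frac{x-\xi}\lambda\Big)q\,dx=0,\qquad \int\phi_R\Big(\frac{x-\xi}\lambda\Big)q\,dx=\int\phi_R\,q_* . \tag{$M_R$}$$

**Lemma 3.** *For $q=q_*$, the only solution of $(M_R)$ is $(\xi,\lambda)=(0,1)$, and it is nondegenerate.*

*Proof.* Suppose $\xi\ne0$, and take the component of the first integral along $\xi$. Reflect across the hyperplane through $\xi$ perpendicular to $\xi$. Since $q_*$ is strictly radially decreasing, this component is nonzero. So $\xi=0$. The second integral is then strictly increasing in $\lambda$.

The Jacobian at $(0,1)$ is diagonal. Its entries are $\frac14\int\nabla\phi_R\cdot\nabla q_*>0$ and
$$\kappa_R:=-\int y\cdot\nabla\phi_R\,q_*>0. \qquad∎$$

By (2.1), $\kappa_R=16\pi^2+O(R^{-2})$, and $\kappa_R$ is bounded below for $R\ge1$.

## 3. Initial data and trapping conditions

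A number $R_0=R_0(\ell)$ will be fixed in Section 6. Constants $C$ depend only on $\ell$ and $M$, and not on $R_0$. The parameter $\varepsilon$ is always small, with a threshold that may depend on $R_0$.

### 3.1. The data

Let $\xi^\varepsilon=(\varepsilon,0)\in H$ and $y=(x-\xi^\varepsilon)/\varepsilon^2$. Let $\chi$ be a cutoff equal to $1$ on $[0,\frac14]$ and $0$ on $[\frac12,\infty)$. Set
$$v=\frac{\chi(|x-\xi^\varepsilon|/\varepsilon)}{1+|y|^2},\qquad A=v\,g^{-1}dg,\qquad \Phi=(1-v)\sigma .$$
Off the orbit of $\xi^\varepsilon$, this is the invariant connection
$$\mathbf A^\varepsilon=e^{\theta\sigma}\big(A+(\Phi-\sigma)d\theta\big)e^{-\theta\sigma}$$
on the trivial bundle, with the action lifted by $e^{\theta\sigma}$. It vanishes outside a neighbourhood of that orbit, and in particular near the axis.

Extend the bundle across the orbit using the single-valued equivariant transition function $e^{\theta\sigma}ge^{-\theta\sigma}$. By §2.2, $\mathbf A^\varepsilon$ extends smoothly. Define
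$$\mathcal U_\varepsilon=\big\{\mathbf A^\varepsilon+b:\ b\in H^\infty\text{ invariant},\ \ \sup|\nabla^k_{\mathbf A^\varepsilon}b|<\varepsilon\text{ for }0\le k\le1/\varepsilon\big\}.$$
By Sobolev embedding, this set is open in $H^k$ for large $k$.

As $\varepsilon\to0$, data in $\mathcal U_\varepsilon$ rescaled by $\varepsilon^2$ have each derivative of curvature uniformly bounded, and they converge smoothly to $(A_*,\Phi_\sigma)$. By Lemma 3 and the implicit function theorem, $(M_{R_0})$ has a solution
$$\xi(0)=\xi^\varepsilon+o(\varepsilon^2),\qquad\lambda(0)=(1+o(1))\varepsilon^2. \tag{3.1}$$

### 3.2. Trapped solutions

Given $\xi(t)=(a(t),\zeta(t))$ and $\lambda(t)$, let $\Gamma_t$ be the orbit of $\xi(t)$. Define
$$\rho=\min\big\{1,(\lambda^2+\operatorname{dist}(\cdot,\Gamma_t)^2)^{1/2}\big\},\qquad W=\rho^{-2}\big((\lambda/\rho)^{1/2}+\rho^{1/8}\big),$$
$$\eta=a^{1/24},\qquad s=\eta a,\qquad \mathcal T_t=\{x\in H:\rho\le s\}.$$
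We call $\mathcal T_t$ the *tube*. Note that $1\le W\le2\rho^{-2}$.

At $t=0$ the explicit formulas give
$$|\mathbf F|\le C(\lambda^2\rho^{-4}+\varepsilon)\le C\big((\lambda/\rho)^{3/2}+\varepsilon\big)W\quad\text{on }M, \tag{3.2}$$
and, on $\mathcal T_0$,
$$|F^+|\le C\varepsilon,\qquad |B|\le C(\lambda^2\rho^{-3}+\varepsilon),\qquad \big||\Phi|-|\sigma|\big|\le C(\lambda^2\rho^{-2}+\varepsilon). \tag{3.3}$$

A flow starting in $\mathcal U_\varepsilon$ is **trapped on $[0,t_*]$** if $(M_{R_0})$ has a $C^1$ solution $(\xi,\lambda)$ on $[0,t_*]$, starting from (3.1), such that:

- **(T1)** $|\mathbf F|\le8W$ on $M$.
- **(T2)** $a^2|F^+|\le\eta^{-1/2}$ on $\mathcal T_t$.
- **(T3)** $\big|\int_{\mathcal T_t}q-8\pi^2\big|\le1$.
- **(T4)** $|a\dot\xi+e_1|\le\frac1{10}$ and $|a^2\dot\lambda/\lambda+\nu|\le\frac12$.

We allow $t_*=0$, in which case (T4) is omitted. All data in $\mathcal U_\varepsilon$ are trapped in this sense. Indeed, (T2) and (T3) are clear. For (T1), use (3.2) where $\rho/\lambda$ is large, and use (2.1) with $\sqrt{48}<7$ where $\rho/\lambda$ is bounded.

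Since $\nu\ge2$, condition (T4) implies that $a$ and $\lambda$ decrease, and that
$$\frac43\le\frac{d\log\lambda}{d\log a}\le2\nu,\qquad \lambda\le a^{4/3},\qquad t_*\le\varepsilon^2. \tag{3.4}$$
For $t'\le t$ it also gives
$$\begin{gathered}1.8(t-t')\le a(t')^2-a(t)^2\le2.2(t-t'),\\ |\xi(t')-\xi(t)|\le2\min\Big\{\sqrt{t-t'},\ \frac{t-t'}{a(t)}\Big\}.\end{gathered}\tag{3.5}$$
In particular $\lambda/s\le a^{7/24}$. Therefore
$$a^2W\le\eta^{-2}(a^{7/48}+a^{1/8})\le2\eta\qquad\text{where }\rho\ge s. \tag{3.6}$$

Sections 4–7 show that each of (T1)–(T4) holds with room to spare.

## 4. Estimates in the tube

Put $\omega=(\lambda/\rho)^{1/2}+\eta(\rho/s)^{1/8}$. In the tube $r$ is comparable to $a$, and
$$\omega\le2,\qquad W\le\rho^{-2}\omega,\qquad \eta^{-1}a^{-2}\le\rho^{-2}\omega. \tag{4.1}$$

**Lemma 4.** *For small $\varepsilon$, a trapped solution satisfies, in the tube,*
$$|B|\le C\rho^{-1}\omega,\qquad a^2|F^+|+\big||\Phi|^2-|\sigma|^2\big|\le C\big((\lambda/\rho)^{1/2}+\eta\big).$$

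*Proof.* For $t_*=0$ this follows from (3.3), so let $t_*>0$.

*Barriers.* Let
$$V=(\lambda/\rho)^{1/2}+\eta\big(2-(\rho/s)^{1/8}\big),\qquad U=\rho^{-1}\omega .$$
The identity $\Delta\rho^\beta=\beta\rho^{\beta-4}\big(4\lambda^2+(2+\beta)|x-\xi|^2\big)$ gives $-\Delta V\ge\frac14\rho^{-2}\omega$ and $-\Delta U\ge\frac34\rho^{-2}U$.

By (T4), $|\partial_t\rho|\le C/a$, and the logarithmic time derivatives of $\lambda,\eta,s$ are $O(a^{-2})$. Since $\rho\le\eta a$, and by (4.1), the time derivative and drift terms are at most $C\eta\rho^{-2}\omega$ for $V$ and $C\eta\rho^{-2}U$ for $U$. Hence
$$L_\pm V\ge\tfrac15\rho^{-2}\omega,\qquad L_+U\ge\tfrac12\rho^{-2}U. \tag{4.2}$$
The maximum principle now gives the following rule.

$(*)$ *If $L_\pm u\le C\rho^{-2}\omega$ in the tube, and $u\le CV$ on its initial and lateral boundary, then $u\le C'V$.*

*Boundary values.* Join a point of $\partial\mathcal T_t$ to the axis by a path of length $O(a)$ in $\{\rho\ge s,\ r\le2a\}$. On this path $|B|\le r|\mathbf F|\le C\eta/a$, by (T1) and (3.6). Thus
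$$a^2|F^+|+a|B|+\big||\Phi|-|\sigma|\big|\le C\eta\quad\text{on }\partial\mathcal T_t. \tag{4.3}$$
Together with (3.3), this supplies the boundary inequalities used below. In particular, (2.4) gives $|\Phi|\le C$ in the tube.

*A first bound for $B$.* Let $u=\lambda|B|+|\Phi|^2-|\sigma|^2$. We use (2.4), (2.5), $\dot\lambda\le0$ and $\lambda^2|F|\le16$ to obtain
$$L_+u\le C\lambda(|F|+a^{-2})|B|+C|F|-2|B|^2\le C(|F|+a^{-2})\le C\rho^{-2}\omega .$$
By $(*)$, $u\le CV\le C$. So $|B|\le C/\lambda$.

*Decay of $B$.* By (2.5) and (4.1),
$$L_+|B|\le C(\omega+\eta^2)\rho^{-2}|B|+C\rho^{-2}U.$$
Choose $N=N(\ell)$ so large that $C(\omega+\eta^2)\le\frac14$ on $\{N\lambda\le\rho\le s\}$ for small $\varepsilon$. On the parabolic boundary of this region, $|B|\le CU$, by (3.3), (4.3) and the first bound. Comparison for the operator $L_+-\frac14\rho^{-2}$, using (4.2), gives $|B|\le CU$ throughout the region. For $\rho\le N\lambda$ the same estimate follows from the first bound.

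*Conclusion.* We now have $|B|^2\le C\rho^{-2}\omega$. Hence $(*)$ applies to $\pm(|\Phi|^2-|\sigma|^2)$. Finally, (2.6), (T2), (4.1) and $\dot a\le0$ give
$$L_-(a^2|F^+|)\le C\big(\eta^{-1}a^{-2}+|F|+|B|^2\big)\le C\rho^{-2}\omega .$$
So $(*)$ applies to $a^2|F^+|$ as well. ∎

## 5. The core

A **collapsing sequence** consists of flows $\mathbf A_m$ starting in $\mathcal U_{\varepsilon_m}$ and trapped on $[0,t_m]$, with $a_m\to0$. Here $a_m,\xi_m,\lambda_m$ denote the parameters at time $t_m$. This covers both the case $\varepsilon_m\to0$ and the case of one fixed solution whose circle collapses.

Use hats for fields rescaled to the variables
$$y=(x-\xi_m)/\lambda_m,\qquad \tau=(t-t_m)/\lambda_m^2 .$$
Thus $\hat F=\lambda_m^2F$, $\hat\Phi=\Phi$, $\hat B=\lambda_mB$ and $\hat q=\lambda_m^4q$.

**Lemma 5.** *Along a collapsing sequence, $\int_{\mathcal T_{t_m}}q\to8\pi^2$. After passing to a subsequence and changing gauge, $(\hat A_m,\hat\Phi_m)$ converges locally smoothly, up to $\tau=0$, to a static pair $(A_*,\Phi_{\sigma'})$ with $|\sigma'|=|\sigma|$. The rescaled five-dimensional flows converge to the pull-back of $A_*$.*

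*Proof.* We may assume that $-t_m/\lambda_m^2\to\tau_0\in[-\infty,0]$. If $\tau_0$ is finite, then $\varepsilon_m\to0$ by (3.5), so the rescaled initial data converge smoothly. On bounded $\tau$-intervals, (T4) gives $\lambda(t)/\lambda_m\to1$ and $(\xi(t)-\xi_m)/\lambda_m\to0$.

By (T1), $|\hat{\mathbf F}_m|\le16$, so (F2) bounds all derivatives of the curvature. Use the radial gauge at $\tau=0$. A subsequence of $\hat A_m$ then converges smoothly. The fields $\hat\Phi_m$ are bounded and solve the linear parabolic equation in (2.3), so a subsequence of them converges too. Call the limit $(A_\infty,\Phi_\infty)$.

Since $r/\lambda_m\to\infty$, the terms of (2.3) containing $r^{-1}$ disappear in the limit. So does the component $\Phi\,d\theta$ of the five-dimensional connection.

*The connection.* By Lemma 4, $|\hat F_m^+|\le C\lambda_m^2/a_m^2\to0$. Thus $A_\infty$ is anti-self-dual, and hence static. By (T1),
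$$\int_{N\lambda\le\rho\le s}|F|^2\,dx\le C(N^{-1}+s^{1/4}). \tag{5.1}$$
It follows that $\int_{\mathcal T_{t_m}}q\to\int|F_{A_\infty}|^2$. By (T3) and (F4), this number is $8\pi^2$, and $A_\infty$ is a translate and dilate of $A_*$. The conditions $(M_{R_0})$ pass to the limit, so $A_\infty=A_*$ by Lemma 3.

*The Higgs field.* We have $\partial_\tau\Phi_\infty=\nabla_i\nabla_i\Phi_\infty$. Lemma 4 gives, uniformly in $\tau$,
$$|D\Phi_\infty|\le C\langle y\rangle^{-3/2},\qquad\big||\Phi_\infty|^2-|\sigma|^2\big|\le C\langle y\rangle^{-1/2}.$$
Use the gauge of §2.2 in which $A_*=O(|y|^{-3})$. Integrating along rays and spheres gives
$$\Phi_\infty=\sigma'(\tau)+O(|y|^{-1/2}),\qquad|\sigma'(\tau)|=|\sigma|.$$
Let $\chi_1$ be a test function of integral one supported in $\{1<|y|<2\}$. The equation and one integration by parts give
$$\frac d{d\tau}\,N^{-4}\int\chi_1(y/N)\Phi_\infty\,dy=O(N^{-5/2}).$$
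Letting $N\to\infty$ shows that $\sigma'$ is constant.

The function $w=|\Phi_\infty-\Phi_{\sigma'}|$ is therefore a subsolution of the heat equation with $w\le C\langle y\rangle^{-1/2}$. If $\tau_0=-\infty$, comparison from times $\tau'\to-\infty$ gives $w=0$. If $\tau_0$ is finite, then $\Phi_\infty(\tau_0)$ is covariantly harmonic, by the choice of data. So $w(\tau_0)$ is subharmonic and decays at infinity. It therefore vanishes, and again $w=0$. ∎

## 6. The modulation equations

**Lemma 6.** *Let $\tilde F=F^--F^+$ and $S_{ik}=\langle F^+_{ij},F^-_{kj}\rangle$. The tensor $S$ is symmetric and trace free, and for $\phi\in C_c^\infty(H)$,*
$$\begin{aligned}\frac d{dt}\int\phi q={}&-\int r^{-1}\partial_1\phi\,q+4\int\partial_{ik}\phi\,S_{ik}\\&+4\int\partial_k\phi\,\langle\nabla_iF_{ij},F^+_{kj}\rangle+2\int r^{-2}\partial_k\phi\,\langle[\Phi,B_j],\tilde F_{kj}\rangle .\end{aligned}$$

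*Proof.* Self-dual and anti-self-dual $4\times4$ matrices commute and are orthogonal. This gives the properties of $S$. Also $\langle F^\pm_{ij},F^\pm_{kj}\rangle=\frac12|F^\pm|^2\delta_{ik}$. Hence
$$\langle F_{ij},\tilde F_{kj}\rangle=\tfrac12q\,\delta_{ik},\qquad \langle F_{ij},F_{kj}\rangle-\tfrac12|F|^2\delta_{ik}=2S_{ik}.$$
Taking the divergence of the second identity and using the Bianchi identity gives $\langle\nabla_iF_{ij},F_{kj}\rangle=2\partial_iS_{ik}$.

The Bianchi identity also says that $\nabla_k\tilde F_{kj}=0$. Therefore $\partial_tq=2\partial_k\langle\partial_tA_j,\tilde F_{kj}\rangle$. Multiply by $\phi$, integrate by parts and insert (2.3). In the term containing $\nabla_iF_{ij}$, write $\tilde F=F-2F^+$ and integrate by parts once more. ∎

**Proposition 7.** *Fix $R\ge1$ and a collapsing sequence. Suppose that $(\xi_m',\lambda_m')$ solves $(M_R)$ at time $t_m$, with $\xi'_m-\xi_m=o(\lambda_m)$ and $\lambda_m'/\lambda_m\to1$. For large $m$ this solution continues uniquely to a $C^1$ solution $(\xi'(t),\lambda'(t))$ near $t_m$. At time $t_m$,*
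$$a\dot\xi'+e_1\to0,\qquad \limsup_{m\to\infty}\Big|a^2\frac{\dot\lambda'}{\lambda'}+\nu\Big|\le C_1R^{-1/2},$$
*where $C_1$ depends only on $\ell$.*

*Proof.* The continuation follows from Lemmas 3 and 5 and the implicit function theorem. It suffices to prove the limits along a subsequence as in Lemma 5. The two sets of parameters give asymptotically identical rescalings, so we drop the primes.

Apply Lemma 6 to $\phi=P((x-\xi)/\lambda)$, where $P\in C_c^\infty(\mathbb R^4)$ is fixed. Include the time dependence of $\xi$ and $\lambda$, and expand $r^{-1}=a^{-1}-\lambda y_1a^{-2}+O(\lambda^2a^{-3})$. This gives
$$\begin{aligned}a^2\frac d{dt}\int P\Big(\frac{x-\xi}\lambda\Big)q\,dx={}&-\frac a\lambda(a\dot\xi+e_1)\cdot\int\nabla P\,\hat q-a^2\frac{\dot\lambda}\lambda\int y\cdot\nabla P\,\hat q\\&+\int y_1\partial_1P\,q_*+E(P)+h(P)+o(1),\end{aligned}\tag{6.1}$$
where, with $B_*=D\Phi_{\sigma'}$,
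$$E(P)=4\int\partial_{ik}P\,\langle a^2F^+_{ij},\hat F^-_{kj}\rangle\,dy,\qquad h(P)=2\int\partial_kP\,\langle[\Phi_{\sigma'},B_{*j}],F_{*kj}\rangle\,dy .$$
The third term of Lemma 6 contributes $4\int\partial_kP\langle\hat\nabla_i\hat F_{ij},a^2F^+_{kj}\rangle\,dy$. This is $o(1)$, because $a^2F^+$ is bounded and $A_*$ is a Yang–Mills connection.

To compute $h$, use $[F_{*kj},\Phi_{\sigma'}]=\nabla_kB_{*j}-\nabla_jB_{*k}$ and $\nabla_jB_{*j}=0$. These give
$$\langle[\Phi_{\sigma'},B_{*j}],F_{*kj}\rangle=\tfrac12\partial_k|B_*|^2-\partial_j\langle B_{*j},B_{*k}\rangle .$$
Hence
$$h(P)=\int\big(2\partial_{jk}P\,\langle B_{*j},B_{*k}\rangle-\Delta P\,|B_*|^2\big).$$

*The scale.* Take $P=\phi_R$. By $(M_R)$, the left side of (6.1) and the first term on the right vanish. The remaining terms are as follows.

- By radial symmetry, $\int y_1\partial_1\phi_R\,q_*=-\kappa_R/4$.
- Since $\nabla^2\phi_R=-I$ for $|y|\le R$, (2.2) gives $h(\phi_R)=2\int|B_*|^2+O(R^{-2})=4\pi^2\ell^2+O(R^{-2})$.
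- Since $S$ is trace free, only the annulus $R\le|y|\le2R$ contributes to $E(\phi_R)$. There $a^2|F^+|\le CR^{-1/2}+o(1)$ by Lemma 4, and the integral of $|F_*|$ is at most $C$. So $|E(\phi_R)|\le CR^{-1/2}+o(1)$.

Therefore
$$a^2\frac{\dot\lambda}\lambda=\frac14-\frac{4\pi^2\ell^2}{16\pi^2}+O(R^{-1/2})+o(1)=-\nu+O(R^{-1/2})+o(1).$$

*The centre.* Take $P=\partial_k\phi_R$ for $k=1,\dots,4$. The left side of (6.1) again vanishes, and all terms on the right except the first are bounded. The matrix $\int\nabla^2\phi_R\,\hat q$ has an invertible limit. Thus $a\dot\xi+e_1=O(\lambda/a)\to0$. ∎

**We now fix $R_0$ so that $C_1R_0^{-1/2}\le\frac14$.** This is not circular, since the constants in Lemma 4 do not depend on $R_0$.

## 7. Outside the core

**Lemma 8.** *Take a collapsing sequence with $\varepsilon_m\to0$, and points $x_m\in M$. Let $\rho_m$ and $W_m$ be the values of $\rho$ and $W$ at $(x_m,t_m)$. If $\rho_m/\lambda_m\to\infty$, then $|\mathbf F_m|(x_m,t_m)/W_m\to0$.*

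*Proof.* Suppose that the ratio is bounded below along a subsequence. We pass to further subsequences freely.

We use the following observation near the initial time. Suppose that $0\le u\le C$ and $(\partial_t-\Delta)u\le C$ on a fixed small ball, and that $u\le\delta$ at $t=0$. Comparison with $\delta+C''\operatorname{dist}^2+C't$ gives
$$u\le\delta+C't\quad\text{at the centre.} \tag{7.1}$$
If $\rho_m$ is bounded below, apply this to $u=|\mathbf F_m|$ near $x_m$, using (F2), (T1), (3.2) and $t_m\le\varepsilon_m^2$. It gives $|\mathbf F_m|(x_m,t_m)\to0$, a contradiction. So $\rho_m\to0$, and consequently $\rho_m^2W_m\to0$.

**Step 1: rescaling.** In five dimensions put $X=(x-x_m)/\rho_m$ and $\tau=(t-t_m)/\rho_m^2$. Let $f_m$ be the rescaled curvature divided by $\rho_m^2W_m$. Then $|f_m|(0,0)\ge c>0$. Let $\tau_m=-t_m/\rho_m^2\to\tau_0\in[-\infty,0]$.

By (3.5), the rescaled circles converge to sets $\Sigma_\tau$. Write $\mathsf d=\operatorname{dist}(X,\Sigma_\tau)$, so that $\mathsf d(0,0)=1$. There are two cases.

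*(i) $a_m/\rho_m\to\infty$.* On bounded $\tau$-intervals $\lambda(t)/\lambda_m\to1$. By (3.5), $\Sigma_\tau$ is a fixed straight line. By (T1),
$$\limsup|f_m|\le8(\mathsf d^{-5/2}+\mathsf d^{-15/8}), \tag{7.2}$$
locally uniformly off the line.

*(ii) $a_m/\rho_m$ is bounded.* For $\tau<0$, the set $\Sigma_\tau$ is a circle of radius at least $\sqrt{1.8|\tau|}$, and it depends on $\tau$ in a locally Lipschitz way. On bounded $\tau$-intervals we have $a(t)=O(\rho_m)$, so $\lambda(t)=O(\rho_m^{4/3})$. Thus $(\lambda(t)/\rho_m)^{1/2}=O(\rho_m^{1/6})=o(\rho_m^{1/8})$, and (T1) gives the stronger bound
$$\limsup|f_m|\le8\,\mathsf d^{-15/8}. \tag{7.3}$$

Suppose $\tau_0$ is finite. In both cases $\lambda(0)/\rho_m\to0$, so (3.2) shows that $f_m(\cdot,\tau_m)\to0$ locally uniformly off $\Sigma_{\tau_0}$. By (7.1),
$$|f_m|(X,\tau)\le o(1)+C_X(\tau-\tau_m)\qquad(X\notin\Sigma_{\tau_0},\ \tau\text{ near }\tau_m). \tag{7.4}$$
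In particular $\tau_0\neq0$.

**Step 2: the linear limit.** The region $\Omega=\{(X,\tau):\tau_0<\tau<0,\ X\notin\Sigma_\tau\}$ is simply connected. Regard the rescaled flows as connections over $\Omega$. Since $\rho_m^2W_m\to0$, their space-time curvatures tend to zero with all derivatives, by (F2). The same estimates bound all derivatives of $f_m$ locally.

By (F5), in suitable gauges $f_m$ converges to a time-dependent $\mathfrak{su}(2)$-valued two-form $f$ satisfying
$$(\partial_\tau-\Delta)f=0,\qquad df=0\qquad\text{on }\Omega .$$
Here $\Delta$ and $d$ act on $\mathbb R^5$, and the second equation comes from the Bianchi identity. The functions $|f_m|$ are uniformly Lipschitz near $(0,0)$ for $\tau\le0$. Hence $f\not\equiv0$.

**Step 3: the singular set is removable.** The form $f$ is locally integrable by (7.2). Consider the distribution $\Xi=(\partial_\tau-\Delta)f$ on $\mathbb R^5\times(\tau_0,0)$. We cut off test forms at distance $\delta$ from $\Sigma_\tau$. The cutoff region has locally a volume $O(\delta^4)$.

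In case (ii), (7.3) shows that the resulting error is $O(\delta^{4-2-15/8})\to0$. So $\Xi=0$.

In case (i), let $Y_1,\dots,Y_4$ be coordinates normal to the line and vanishing on it. The error in the equation $df=0$ is $O(\delta^{4-1-5/2})\to0$. Hence $df=0$ across the line, and so $d\Xi=0$. For test forms multiplied by $Y_i$, the error in the heat equation is also $O(\delta^{4-1-5/2})$. Thus $Y_i\Xi=0$. It follows that
$$dY_i\wedge\Xi=d(Y_i\Xi)-Y_i\,d\Xi=0\qquad(i=1,\dots,4).$$
A two-form whose wedge product with four independent one-forms vanishes is zero. So $\Xi=0$ in this case too.

**Step 4: a Liouville theorem.** Now $f$ is a smooth solution of the heat equation on $\mathbb R^5\times(\tau_0,0)$. For any line or circle and any $0<\gamma<4$, the integral of $\mathsf d^{-\gamma}$ over any ball of radius $L$ is at most $C_\gamma L^{5-\gamma}$. By (7.2) and interior estimates, $f$ is therefore bounded on compact time intervals. For $\tau_0<\tau'<\tau<0$ we obtain
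$$f(\tau)=e^{(\tau-\tau')\Delta}f(\tau'),\qquad |f(\tau)|\le C\big((\tau-\tau')^{-5/4}+(\tau-\tau')^{-15/16}\big).$$

If $\tau_0=-\infty$, letting $\tau'\to-\infty$ gives $f=0$. If $\tau_0$ is finite, then (7.4) shows that $f(\tau')\to0$ almost everywhere as $\tau'\downarrow\tau_0$. By (7.2), $f(\tau')$ is bounded in $L^{3/2}$ on unit balls, uniformly in the ball and in $\tau'$. The representation formula again gives $f=0$. This contradicts Step 2. ∎

## 8. Proof of Theorem 1

### The solution stays trapped

We claim that, for small $\varepsilon$, a solution trapped on $[0,t_*]$ has the following properties at time $t_*$:

1. $|\mathbf F|\le7W$.
2. (T2) and (T3) hold strictly.
3. The rescaled Jacobian of $(M_{R_0})$ has uniformly bounded inverse, and the local continuation of $(\xi,\lambda)$ satisfies (T4) strictly.

Otherwise there is a collapsing sequence of counterexamples with $\varepsilon_m\to0$. Lemmas 4 and 5 give property 2 for large $m$. Lemmas 3 and 5, Proposition 7 and the choice of $R_0$ give property 3.

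Suppose that property 1 fails at points $x_m$. By Lemma 8, $\rho_m/\lambda_m$ is bounded. By invariance we may take $x_m\in H$, and we may assume that $(x_m-\xi_m)/\lambda_m\to y$. Lemma 5 then gives
$$\limsup\frac{|\mathbf F_m|}{W}(x_m,t_m)\le\frac{\sqrt{48}\,\langle y\rangle^{-4}}{\langle y\rangle^{-5/2}}<7.$$
This contradiction proves the claim.

Fix such an $\varepsilon$ and put $\mathcal U=\mathcal U_\varepsilon$. Consider a flow starting in $\mathcal U$, with maximal time $T$. It is trapped at $t=0$. By the claim and continuity, trapping on $[0,t_*]$ extends to a longer interval.

Suppose next that the flow is trapped on $[0,t]$ for every $t<t_*$, where $t_*<T$. The curvature is bounded up to $t_*$, so the second condition in $(M_{R_0})$ bounds $\lambda$ from below. By (3.4), $a$ is bounded below too. By (T4), the parameters have limits at $t_*$. By property 3 they extend in $C^1$, so the flow is trapped on $[0,t_*]$.

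Hence the flow is trapped on $[0,t]$ for all $t<T$, and $T\le\varepsilon^2$ by (3.4).

### Proof of (a)

By (F1) the curvature is unbounded as $t\uparrow T$. Since $|\mathbf F|\le16\lambda^{-2}$, we have $\lambda\to0$. Then $a\to0$ by (3.4). Thus every sequence $t_m\uparrow T$ gives a collapsing sequence.

Proposition 7 gives $a\dot\xi\to-e_1$. Integrating yields the asymptotics of $a$ and $\zeta$. Condition (T1) bounds the curvature away from the limit point $p$.

### Proof of (b)

Fix any $R\ge1$. By Lemmas 3 and 5, for $t$ near $T$ the conditions $(M_R)$ have a $C^1$ solution $(\xi_R,\lambda_R)$ with $\xi_R-\xi=o(\lambda)$ and $\lambda_R/\lambda\to1$. Apply Proposition 7 to this solution and integrate, using $a^2=(2+o(1))(T-t)$. We get
$$\limsup_{t\uparrow T}\Big|\frac{2\log\lambda(t)}{\log(T-t)}-\nu\Big|\le C_1R^{-1/2}.$$
Letting $R\to\infty$ gives the rate for $\lambda$.

By Lemma 5, $\lambda^2|\mathbf F|\to\sqrt{48}$ on $\Gamma_t$. Since $\lambda^2|\mathbf F|\le16$ everywhere, the rate for the curvature follows.

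### Proof of (c)

The first assertion is Lemma 5. For the second, consider a smooth blow-up limit at scales $\delta_m\to0$, and a point where its curvature is nonzero.

At the corresponding points of the flow, $|\mathbf F|\le16\rho^{-2}$ forces $\rho=O(\delta_m)$. So $\lambda=O(\delta_m)$, and the circle lies within distance $O(\delta_m)$. Since $\lambda^2|\mathbf F|\to\sqrt{48}$ on the circle, smooth convergence also forces $\delta_m=O(\lambda)$. Lemma 5 now identifies the limit.

### Proof of (d)

By (a), the rescaled circles converge to $\{r=\sqrt{-2\tau},\ z=0\}$. Off this circle $\delta^2W\to0$ locally uniformly, so $\mathbf F^\delta\to0$ there.

By invariance and Lemma 5, the region $\{|x-\xi|\le N\lambda\}$ carries limiting energy $\int_{|y|\le N}q_*$ per unit length of the circle. As in (5.1), the rest of a rescaled ball of radius $L$ carries energy at most $CL\big(N^{-1}+O(\delta^{1/4})\big)$. Let $\delta\to0$ and then $N\to\infty$. This proves (d), and completes the proof of Theorem 1. ∎
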